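\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{float}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\setlist{nosep,leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\range}{range}
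\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\val}{val}

\title{\bfseries The Price of Comparisons in\\ Linear Combinatorial Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\cF\subseteq\{0,1\}^n$ be a family over which explicit linear functions can be minimized efficiently. We ask whether a \emph{hidden} linear function can also be minimized efficiently, when a query only reveals which of two members of $\cF$ is cheaper. Cohen-Addad et al.~\cite{CA} showed that $\widetilde O(n^2)$ comparisons always suffice given exponential time, and asked when polynomial time is possible. Efficient algorithms have been found one problem at a time, most recently for weighted minimum cut by Fox and Woodruff~\cite{FW}.

We answer the general question. For every family with a linear optimization oracle and all real weights, comparisons suffice to find a solution within an $\eps$ fraction of the range of the objective in time
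\[
2^{O(\log(1/\eps)\,\log^2(n/\eps))}.
\]
This gives exact quasi-polynomial algorithms for all such families with polynomially bounded integer weights, and for all totally unimodular $0/1$ programs with arbitrary real weights.

A polynomial-time reduction does not exist. Even for weights in $\{0,1\}$, exact optimization can require $n^{\Omega(\log n/\log\log n)}$ oracle calls. It can require $2^{n^{\Omega(1)}}$ calls if the weights are large, or if the optimization oracle accepts only nonnegative objectives, as minimum-cut algorithms do. The bounds carry over to explicit families under standard assumptions. In particular, there is a linear optimization problem that is solvable in polynomial time with value queries and is NP-hard with comparisons.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a nonempty family $\cF\subseteq\{0,1\}^n$ of feasible solutions, such as the perfect matchings of a graph, and a hidden weight vector $w\in\R^n$. The task is to find $x\in\cF$ minimizing $\ip wx$. In the \emph{comparison model} of Cohen-Addad et al.~\cite{CA}, a query consists of two solutions $x,y\in\cF$, and the answer is the sign of $\ip w{x-y}$.

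For an efficient algorithm to be possible, the problem should at least be easy when the weights are known. An \emph{optimization oracle} for $\cF$ takes a vector $c\in\Q^n$ and returns a minimizer of $\ip cx$ over $\cF$, breaking ties arbitrarily. If queries returned the values $\ip wx$, such an oracle would be enough. We would use it to find an affine basis of $\cF$, query the basis, and optimize the resulting explicit function.

For comparisons, the situation has been unclear. Cohen-Addad et al.\ proved that $\widetilde O(n^2)$ comparisons suffice for every family~\cite[Theorem~1.1]{CA}, but their algorithm enumerates $\cF$. They asked when optimization can be done efficiently, and in particular whether their algorithm has an efficient implementation for families with an optimization oracle and a sampling oracle~\cite[Section~2.2]{CA}. They also gave polynomial-time algorithms for several individual problems. Fox and Woodruff~\cite{FW} then settled weighted minimum cut, the motivating example of~\cite{CA}. These algorithms rely on the structure of the problem at hand, which leaves the underlying question open:
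\begin{quote}
\emph{Is every tractable linear optimization problem still tractable when the objective is accessible only through comparisons?}
\end{quote}
We show that the answer is no. We also show that, for polynomially bounded integer weights and an unrestricted optimization oracle, the loss is only quasi-polynomial.

\subsection{Results}\label{sec:results}

Write $\range(w)\coloneqq\max_{x\in\cF}\ip wx-\min_{x\in\cF}\ip wx$. A solution is \emph{$\eps$-optimal} if its weight exceeds the minimum by at most $\eps\cdot\range(w)$. An oracle call counts as one step in our running times. The first result is an algorithm for all families.

\begin{theorem}[Quasi-polynomial optimization from comparisons]\label{thm:upper}
Let $\cF\subseteq\{0,1\}^n$ be nonempty, let $w\in\R^n$, and let $\eps\in(0,1/2]$. There is a randomized algorithm that, given an optimization oracle for $\cF$ and a comparison oracle for $w$, returns an $\eps$-optimal solution with probability at least $1-\eps$. It makes $\poly(n/\eps)$ comparisons and runs in time
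\[
2^{O(\log(1/\eps)\,\log^2(n/\eps))}.
\]
\end{theorem}

To our knowledge, no subexponential running time was previously known for general families, even for weights in $\{0,1\}$. The theorem yields exact algorithms in two settings.

\begin{corollary}[Exact optimization]\label{cor:exact}
With the same oracles, a minimizer can be found with probability at least $2/3$
\begin{enumerate}[label=(\roman*)]
\item in time $2^{O(\log^3(nB))}$, if the weights are integers in $[-B,B]$ for a known $B\ge1$;
\item in time $2^{O(\log^3 n)}$ for arbitrary real weights, if $\conv(\cF)$ is the intersection of $[0,1]^n$ with an affine subspace, or if $\cF=\{x\in\{0,1\}^n: Cx\le b\}$ for a given totally unimodular matrix $C$ with $\poly(n)$ rows and a given integer vector $b$.
\end{enumerate}
\end{corollary}

Part~(i) applies, for example, to stable sets in perfect graphs, where the known optimization oracles use semidefinite programming~\cite{GLS}.

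The next theorem shows that quasi-polynomial time is necessary in Theorem~\ref{thm:upper}, and that Corollary~\ref{cor:exact}(i) cannot be extended to arbitrary weights. It also considers a \emph{nonnegative} optimization oracle, which accepts only vectors $c\geq0$.

\begin{theorem}[Oracle lower bounds]\label{thm:oracle}
Consider randomized algorithms that may call an optimization oracle, a membership oracle, a uniform sampler for $\cF$, and the comparison oracle. For infinitely many $n$, finding a minimizer with probability at least $2/3$ requires
\begin{enumerate}[label=(\roman*)]
\item $n^{\Omega(\log n/\log\log n)}$ calls, for weights in $\{0,1\}$;
\item $2^{\Omega(n^{1/4})}$ calls, for nonnegative integer weights with $\poly(n)$ bits;
\item $2^{\Omega(n^{1/3})}$ calls, for weights in $\{0,1\}$, if the optimization oracle is nonnegative.
\end{enumerate}
In each case, the hard instances can be solved in polynomial time if comparisons are replaced by value queries on $\cF$.
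\end{theorem}

Minimum cut has only a nonnegative optimization oracle, since negative weights encode maximum cut. Part~(iii) therefore shows that the polynomial-time algorithm of Fox and Woodruff cannot be a special case of a reduction that works for all families with such an oracle.

The separation is not an artifact of oracle access to $\cF$.

\begin{theorem}[Hardness for explicit families]\label{thm:explicit}
For each of the three settings of Theorem~\ref{thm:oracle}, there are families $\cF_\Phi$, indexed by 3-CNF formulas $\Phi$, for which the membership oracle and the optimization oracle of that setting are computable in polynomial time from $\Phi$. Suppose that a randomized algorithm, given $\Phi$ and a comparison oracle, finds a minimizer with probability at least $2/3$.
\begin{enumerate}[label=(\alph*)]
\item In setting (i), running time $n^{o(\log n/\log\log n)}$ would refute the randomized exponential time hypothesis.
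\item In settings (ii) and (iii), polynomial running time would imply $\mathrm{NP}=\mathrm{RP}$.
\end{enumerate}
\end{theorem}

Here the randomized exponential time hypothesis states that 3-SAT on $k$ variables has no bounded-error algorithm running in time $2^{o(k)}$; see~\cite{IP}.

\subsection{Technical overview}\label{sec:overview}

Comparisons do not determine $w$, even approximately. Both the algorithm and the lower bounds concern the objectives that remain possible after a list of solutions has been sorted.

\paragraph{The algorithm (Theorem~\ref{thm:upper}).}
Suppose that we have sorted solutions $y_0,\ldots,y_m$, and that an unseen solution $y^*$ is noticeably cheaper than $y_0$. We look for an explicit objective $c$ under which $y^*$ is cheaper than every listed solution. The optimization oracle must then return something new. Such a $c$ need not be close to $w$. It may misjudge each $y_i$ by as much as the amount by which $y_i$ is worse than $y_0$.

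We find $c$ by a random guess. The unknown weights of the listed solutions form a monotone sequence. We first guess a step function with polylogarithmically many steps that approximates this sequence multiplicatively. The relative error is small and monotone on each step, so it has a representation of small Euclidean norm as a combination of dyadic intervals. We sample the coefficients from a Gaussian distribution, restricted to those sequences that arise from some linear objective. With quasi-polynomially small probability, the sample is the truth plus typical Gaussian noise. That noise is small on the list, and it does not hurt $y^*$ at least half of the time.

With real weights, new solutions could keep appearing. When the list becomes long, we therefore choose a random consecutive pair, treat it as an approximate tie, and restart the list. A determinant argument bounds the number of restarts.

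\paragraph{The lower bounds (Theorems~\ref{thm:oracle} and~\ref{thm:explicit}).}
We hide one solution, the \emph{needle}, among public solutions called \emph{decoys}. The needle and the weights both encode a secret string, but the order of the decoys does not depend on it. The decoys are chosen so that an objective which prefers the needle to all of them must reveal the secret.

The secret consists of $K$ thresholds, each with $2^\ell$ possible positions. The decoys that protect one threshold have weights that are monotone in the position, so they fit in a single range of magnitudes without revealing it. The needle tests the $\ell$ positions visited by a binary search for that threshold. Thus each range of magnitudes hides $\ell$ bits. With polynomially bounded values, we can take $\ell=\Theta(\log n)$ and $K=\Theta(\log n/\log\log n)$. With exponentially large values, we can take $K=n^{\Omega(1)}$.

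\subsection{Related work}\label{sec:related}

\paragraph{Comparisons between feasible solutions.}
The query bound of~\cite{CA} builds on the inference dimension of Kane, Lovett, Moran, and Zhang~\cite{KLMZ}; see also~\cite{KLM}. Cohen-Addad et al.\ also reduce optimization to an oracle that produces comparison certificates of optimality. Our lower bounds show that an optimization oracle cannot take its place. Their Global Subspace Learning method stores ties as linear constraints on $w$, and Fox and Woodruff~\cite{FW} give an online version of it. Our approximate ties are a real-valued analogue of this idea.

Fox and Woodruff minimize symmetric submodular functions with $O(n^3)$ comparisons, using an ordering of Iwata and Konno~\cite{IK}. Their lower bounds count comparisons. Ours concern the computation needed to decide which comparisons to make. Comparison oracles have also been studied for packing linear programs~\cite{BBDM} and for continuous optimization~\cite{SX}, with different kinds of queries.

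\paragraph{Tools.}
We use barycentric spanners, due to Awerbuch and Kleinberg~\cite{AK}, and a determinant potential familiar from linear bandits~\cite{DHK}. The dyadic representation of monotone sequences is the one behind the binary-tree mechanism in differential privacy~\cite{DNPR,CSS}. The Gaussian shift inequality is a standard consequence of the Cameron--Martin formula~\cite{CM}. The binary search in the lower bound is Littlestone's mistake tree for thresholds~\cite{Lit}. We include proofs of the forms that we need.

\subsection{Organization}

Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}, and Section~\ref{sec:exact} derives Corollary~\ref{cor:exact}. Section~\ref{sec:lower} proves Theorems~\ref{thm:oracle} and~\ref{thm:explicit}; it can be read independently. Section~\ref{sec:discussion} lists the questions that remain.

\section{Optimization from comparisons in quasi-polynomial time}\label{sec:upper}

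\subsection{Normalizing the instance}

We first choose coordinates in which both the solutions and the objective are bounded.

\begin{lemma}[Barycentric spanner~\cite{AK}]\label{lem:spanner}
Using the optimization oracle and polynomial time, we can find an affine basis $x_0,\ldots,x_d\in\cF$ of $\cF$ such that every $x\in\cF$ satisfies
\[
x-x_0=\sum_{j=1}^d p_j(x)\,(x_j-x_0)\qquad\text{with }|p_j(x)|\le2\text{ for all }j.
\]
\end{lemma}

\begin{proof}
Start from any $x_0\in\cF$. Minimize and maximize each vector in a basis of the orthogonal complement of the current differences $x_j-x_0$. This either finds a new affinely independent solution or shows that we have an affine basis.

Each $p_j$ extends to an affine function on $\R^n$, so two oracle calls maximize $|p_j|$ over $\cF$. If $|p_j(x)|>2$, replace $x_j$ by $x$. This multiplies the Gram determinant of the differences by more than $4$. The determinant is a positive integer at most $n^d$, so there are $O(d\log n)$ replacements.
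\end{proof}

The algorithm below always terminates within the claimed time, and every solution is optimal if $\range(w)=0$. We may therefore assume that $\range(w)>0$ and $d\geq1$. Replace each $x\in\cF$ by $(p_1(x),\ldots,p_d(x))$, and replace $w$ by the vector with entries $\ip w{x_j-x_0}/\range(w)$. Both oracles carry over to the new coordinates. For the rest of this section, we thus have
\begin{equation}\label{eq:normal}
P\subseteq[-2,2]^d,\qquad w\in[-1,1]^d,\qquad \max_{y\in P}\ip wy-\min_{y\in P}\ip wy=1,
\end{equation}
where $P$ is the finite set of solutions and $d\le n$.

Round $\eps$ down to a power of two. Let $N\coloneqq\max\{n,\,2/\eps,\,N_0\}$ for a sufficiently large absolute constant $N_0\ge100$, and set
\[
\alpha\coloneqq N^{-2},\qquad \delta\coloneqq N^{-4},\qquad M\coloneqq N^7.
\]
For a positive definite matrix $A$, write $\|v\|_A\coloneqq\sqrt{v^\top Av}$. Two points $y,y'$ are \emph{$A$-far} if $\|y-y'\|_{A^{-1}}>1$. If they are not $A$-far, then the Cauchy--Schwarz inequality gives
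\begin{equation}\label{eq:near}
|\ip c{y-y'}|\le\|c\|_A\qquad\text{for every }c\in\R^d.
\end{equation}

\subsection{The algorithm}

The main step is the following lemma, which we prove in Section~\ref{sec:trial}.

\begin{lemma}[Finding a far point]\label{lem:trial}
There are a number $p=2^{-O(\log(1/\eps)\log^2N)}$ and a randomized polynomial-time procedure \textsc{Trial} with the following property. Its input is a rational positive definite matrix $A$ and points $y_0,\ldots,y_m\in P$ with $m<M$. It makes one call to the optimization oracle, makes no comparisons, and returns a point of $P$. Suppose that
\[
\ip w{y_0}\le\cdots\le\ip w{y_m},\qquad \|w\|_A\le\alpha,\qquad\text{and $y_0$ is not $\eps$-optimal.}
\]
Then, with probability at least $p$, the returned point is $A$-far from all of $y_0,\ldots,y_m$.
\end{lemma}

\begin{algorithm}[H]
\caption{Linear optimization from comparisons}\label{alg:main}
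\begin{algorithmic}[1]
\State $A\gets\delta^2I$, and let the list consist of one arbitrary point of $P$
\Loop
  \State Let $y_0,\ldots,y_m$ be the list, in nondecreasing order of weight
  \If{$m=M$}
    \State Choose $i\in[M]$ uniformly at random and let $\Delta\gets y_i-y_{i-1}$
    \State $A\gets A+\Delta\Delta^\top$, and reset the list to $(y_0)$ \Comment{Record an approximate tie}
  \Else
    \State Run \textsc{Trial}$(A,y_0,\ldots,y_m)$ independently $\lceil p^{-1}\ln(2N^{10})\rceil$ times
    \If{some returned point is $A$-far from all of $y_0,\ldots,y_m$}
      \State Insert one such point into the list, using comparisons
    \Else
      \State \Return $y_0$
    \EndIf
  \EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

We call an update of $A$ a \emph{reset}.

\begin{lemma}[Approximate ties]\label{lem:ties}
Algorithm~\ref{alg:main} performs fewer than $N^2$ resets. With probability at least $1-1/N$, the inequality $\|w\|_A\le\alpha$ holds throughout.
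\end{lemma}

\begin{proof}
The matrix $A$ is constant between resets, so the listed points are always pairwise $A$-far. Each reset therefore multiplies $\det A$ by $1+\|\Delta\|_{A^{-1}}^2>2$. Since $\|\Delta\|_2^2\le16d$, the trace of $A$ after $D$ resets is at most $d(\delta^2+16D)$. The arithmetic--geometric mean inequality gives
\[
2^D\delta^{2d}\;\le\;\det A\;\le\;(\delta^2+16D)^d.
\]
For $D=N^2$, this would imply $2^N\le1+16N^{10}$, which is false for $N\ge100$.

At a reset, the $M$ gaps $\ip w{y_i-y_{i-1}}$ are nonnegative and sum to at most $1$. The chosen gap thus exceeds $\delta$ with probability at most $1/(\delta M)=N^{-3}$. By a union bound, with probability at least $1-1/N$, no chosen gap exceeds $\delta$. In that case,
\[
\|w\|_A^2\;\le\;\delta^2d+\delta^2N^2\;\le\;2N^{-6}\;\le\;\alpha^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}, assuming Lemma~\ref{lem:trial}]
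There are at most $M$ insertions between consecutive resets. By Lemma~\ref{lem:ties}, the algorithm runs at most $2N^9$ batches of trials. Comparisons are used only for insertions, so there are $\poly(N)$ of them. The running time is $\poly(N)/p$, as claimed.

Consider a batch that starts with $\|w\|_A\le\alpha$ and with $y_0$ not $\eps$-optimal. By Lemma~\ref{lem:trial}, it fails to find a far point with probability at most $1/(2N^{10})$. Hence the output fails to be $\eps$-optimal with probability at most $1/N+2N^9/(2N^{10})=2/N\le\eps$.
\end{proof}

\subsection{Finding a far point}\label{sec:trial}

Let $\ell\coloneqq\lceil\log_2M\rceil$, and let $\cD$ be the set of dyadic intervals of $[2^\ell]$, including the singletons. For $h\in\R^\cD$ and $i\in[2^\ell]$, define
\[
(Sh)_i\;\coloneqq\;\sum_{I\in\cD\,:\,i\in I}h_I.
\]
This sum has $\ell+1$ terms. We need two elementary facts.

\begin{lemma}[Piecewise monotone sequences are short]\label{lem:dyadic}
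Let $m\le2^\ell$, and partition $[m]$ into at most $r$ intervals. If $u\in[0,\eta]^m$ is nondecreasing on each interval, then some $h\in\R^\cD$ satisfies $(Sh)_i=u_i$ for all $i\in[m]$ and $\|h\|_2^2\le2r\ell\eta^2$.
\end{lemma}

\begin{proof}
Fix an interval $J$ of the partition. For $s\in[0,\eta]$, the set $\{i\in J:u_i>s\}$ is an interval, so it is a disjoint union of at most $2\ell$ dyadic intervals. Let $h^{J,s}$ be the indicator vector of this collection, and let $h^J\coloneqq\int_0^\eta h^{J,s}\,ds$. Then $Sh^J$ equals $u$ on $J$ and vanishes elsewhere, and $\|h^J\|_2\le\eta\sqrt{2\ell}$. The vectors $h^J$ have disjoint supports, so their sum has the required properties.
\end{proof}

\begin{lemma}[Gaussian shift]\label{lem:shift}
Let $\cA$ be an affine subspace of a finite-dimensional inner product space, with direction space $\cA_0$ and minimum-norm point $z_0$. Let $\zeta$ be a standard Gaussian vector in $\cA_0$. For every $z^*\in\cA$ and every measurable $E\subseteq\cA_0$,
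\[
\Pr[z_0+\zeta\in z^*+E]\;\ge\;\Pr[\zeta\in E]^2\,e^{-\|z^*\|^2}.
\]
\end{lemma}

\begin{proof}
Let $s\coloneqq z^*-z_0\in\cA_0$. Since $z_0$ is orthogonal to $\cA_0$, we have $\|s\|\le\|z^*\|$. A change of variables and the Cauchy--Schwarz inequality give
\[
\Pr[\zeta\in E]
=\E\Bigl[\mathbf 1[\zeta\in s+E]\,e^{\ip\zeta s-\|s\|^2/2}\Bigr]
\le\Pr[\zeta\in s+E]^{1/2}\,e^{\|s\|^2/2}.\qedhere
\]
\end{proof}

\paragraph{The procedure.}
Set
\[
\eta\coloneqq\frac1\ell,\qquad
K\coloneqq\bigl\lfloor\log_{1+\eta}(5/\eps)\bigr\rfloor=O\bigl(\ell\log(1/\eps)\bigr),\qquad
\sigma^{-2}\coloneqq2(\ell+1)(\ell+5).
\]
Equip $\R^d\times\R^\cD$ with the inner product whose squared norm is
\[
\|(c,h)\|^2\;\coloneqq\;\frac{\|c\|_A^2}{\alpha^2}+\frac{\|h\|_2^2}{\sigma^2}.
\]
The procedure \textsc{Trial} has three steps.
\begin{enumerate}
\item Choose $n_1,\ldots,n_K\in\{0,\ldots,m\}$ independently and uniformly. For $i\in[m]$, let $\kappa_i$ be the number of indices $j$ with $n_j<i$, and let $a_i\coloneqq(\eps/4)(1+\eta)^{\kappa_i}$.
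\item Let $\cA$ be the set of pairs $(c,h)$ satisfying
\begin{equation}\label{eq:affine}
\ip c{y_i-y_0}+\frac\eps4\;=\;a_i\bigl(1+(Sh)_i\bigr)\qquad\text{for all }i\in[m].
\end{equation}
This affine subspace is nonempty because singletons are dyadic. With the notation of Lemma~\ref{lem:shift}, sample $(c,h)\coloneqq z_0+\zeta$.
\item Call the optimization oracle on a rational vector within $\eps/(8d)$ of $c$ in each coordinate, and return its answer $y$.
\end{enumerate}
By~\eqref{eq:normal}, the returned point satisfies
\begin{equation}\label{eq:round}
\ip cy\;\le\;\min_{y'\in P}\ip c{y'}+\eps/2.
\end{equation}
The mean and covariance of $c$ are rational and can be computed by linear algebra. We analyze exact sampling. An implementation with polynomially many random bits can be coupled to it except with probability $2^{-N}$, which is negligible compared with the success probability below.

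\begin{proof}[Proof of Lemma~\ref{lem:trial}]
Let $y^*$ be a minimizer, so that $\ip w{y^*-y_0}<-\eps$. For $i\in[m]$, let
\[
s_i\;\coloneqq\;\ip w{y_i-y_0}+\eps/4\;\in\;[\eps/4,\,5/4].
\]
This sequence is nondecreasing.

\emph{Guessing the steps.} There is a nondecreasing sequence $\kappa^*\in\{0,\ldots,K\}^m$ such that $\kappa=\kappa^*$ implies
\begin{equation}\label{eq:guess}
a_i\le s_i<(1+\eta)a_i\qquad\text{for all }i\in[m].
\end{equation}
Step~1 produces $\kappa^*$ if each $n_j$ equals the number of indices $i$ with $\kappa^*_i<j$. This happens with probability at least $M^{-K}$. Condition on this event.

The numbers $u_i\coloneqq s_i/a_i-1$ lie in $[0,\eta]$ and are nondecreasing on each of the at most $K+1$ intervals where $\kappa$ is constant. Let $h^*$ be the vector given by Lemma~\ref{lem:dyadic}. Then $z^*\coloneqq(w,h^*)$ satisfies~\eqref{eq:affine}, and
\begin{equation}\label{eq:short}
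\|z^*\|^2\;\le\;1+\frac{2(K+1)\ell\eta^2}{\sigma^2}\;=\;O(K\ell).
\end{equation}

\emph{Typical noise.} Let $E$ be the set of pairs $(\xi,g)\in\cA_0$ satisfying
\begin{equation}\label{eq:noise}
|(Sg)_i|\le1\ \text{ for all }i\in[m],\qquad
\|\xi\|_A\le\alpha\sqrt{10d},\qquad
\ip\xi{y^*-y_0}\le0.
\end{equation}
The vector $\zeta=(\xi,g)$ is distributed as the orthogonal projection onto $\cA_0$ of a standard Gaussian vector in the whole space. Projection does not increase the variance of any linear functional. Hence $(Sg)_i$ has variance at most $(\ell+1)\sigma^2$, and $\E\|\xi\|_A^2\le\alpha^2d$.

By the Gaussian tail bound, the first condition in~\eqref{eq:noise} fails with probability at most $2^\ell\cdot2e^{-(\ell+5)}<0.1$. By Markov's inequality, the second fails with probability at most $0.1$. Both conditions are invariant under $\zeta\mapsto-\zeta$, and the third holds for at least one of $\pm\zeta$. Therefore $\Pr[\zeta\in E]\ge0.4$.

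By Lemma~\ref{lem:shift} and~\eqref{eq:short}, with probability $2^{-O(K\ell)}$ or more, Step~2 produces $c=w+\xi$ for some $(\xi,g)\in E$. Including the guess in Step~1, the probability is still at least $2^{-O(K\ell)}=2^{-O(\log(1/\eps)\log^2N)}$. It remains to show that the returned point $y$ is then far from the list.

\emph{The answer is far.} Since $(\xi,g)\in\cA_0$, equation~\eqref{eq:affine} gives $\ip\xi{y_i-y_0}=a_i(Sg)_i$. By~\eqref{eq:guess} and~\eqref{eq:noise},
\[
\ip c{y_i-y_0}\;\ge\;(s_i-\eps/4)-a_i\;\ge\;-\eps/4\qquad\text{for all }i\in[m].
\]
The bound $\ip c{y_i-y_0}\ge-\eps/4$ also holds for $i=0$. Moreover,
\[
\|c\|_A\;\le\;\alpha\bigl(1+\sqrt{10d}\bigr)\;\le\;5N^{-3/2}\;\le\;\eps/4.
\]
If $y$ were not $A$-far from some $y_i$, then~\eqref{eq:near} would give $\ip c{y-y_0}\ge-\eps/2$. But~\eqref{eq:round} and~\eqref{eq:noise} give
\[
\ip c{y-y_0}\;\le\;\ip c{y^*-y_0}+\eps/2\;\le\;\ip w{y^*-y_0}+\eps/2\;<\;-\eps/2.
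\]
Thus $y$ is $A$-far from every listed point.
\end{proof}

\section{Exact optimization}\label{sec:exact}

We return to the original coordinates, with $\cF\subseteq\{0,1\}^n$. An optimization oracle for $\cF$ gives one for any nonempty subfamily obtained by fixing coordinates: add $\pm(1+\|c\|_1)$ to the corresponding entries of $c$. The next lemma identifies a coordinate that is safe to fix.

\begin{lemma}[Some coordinate choice is expensive]\label{lem:fix}
Suppose that $\conv(\cF)$ is the intersection of $[0,1]^n$ with an affine subspace. Let $J\neq\emptyset$ be the set of coordinates that are not constant on $\cF$. For each $j\in J$ and $\beta\in\{0,1\}$, let $x^{j,\beta}\in\cF$ have $j$th coordinate $\beta$. Then some $x^{j,\beta}$ has weight at least $\range(w)/(2n+1)$ above the minimum.
\end{lemma}

\begin{proof}
Write $\val(x)$ for the weight of $x$ minus the minimum weight. Let $\bar x$ be the average of the $2|J|$ given solutions. For $j\in J$, both $\bar x_j$ and $1-\bar x_j$ are at least $1/(2n)$. For any $y\in\cF$, the point $y'\coloneqq\bar x+(\bar x-y)/(2n)$ therefore lies in $[0,1]^n$. It also lies in the affine subspace, so $y'\in\conv(\cF)$ and $\val(y')\ge0$. Rearranging gives $\val(y)\le(2n+1)\val(\bar x)$. Take $y$ of maximum weight.
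\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
For (i), we have $\range(w)\le nB$, and all solutions have integer weight. Apply Theorem~\ref{thm:upper} with $\eps=1/(3nB)$.

For (ii), first suppose that $\conv(\cF)$ is the intersection of the cube with an affine subspace. Fixing a coordinate preserves this property. Set $\eps\coloneqq1/(6n^2)$. For every nonconstant coordinate $j$ and each $\beta\in\{0,1\}$, use Theorem~\ref{thm:upper} to find an $\eps$-optimal solution $x^{j,\beta}$ of the subfamily with $x_j=\beta$. Use comparisons to find the heaviest of these solutions, say $x^{j,\beta}$, and fix $x_j=1-\beta$. Repeat on the remaining subfamily until it has one member.

There are at most $2n^2$ calls to Theorem~\ref{thm:upper}, so all succeed with probability at least $2/3$. Suppose that they do, and consider one round. If the current range is zero, every remaining solution is optimal. Otherwise, Lemma~\ref{lem:fix} shows that the heaviest solution $x^{j,\beta}$ exceeds the minimum by more than $\eps$ times the current range. Since it is $\eps$-optimal in its subfamily, no minimizer has $x_j=\beta$. Thus every round retains a minimizer.

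Finally, let $\cF=\{x\in\{0,1\}^n:Cx\le b\}$ with $C$ totally unimodular. Delete the rows with $b_i\ge n$, which are redundant. Every remaining slack is at most $2n$, so we can write it as a sum of $2n$ new variables in $[0,1]$, each of weight zero. Appending unit columns preserves total unimodularity, so the resulting intersection of a cube with an affine subspace has integral vertices~\cite[Chapter~19]{Sch}. It has $\poly(n)$ coordinates. Linear programming provides its optimization oracle, and comparisons are made on the original coordinates. The previous case applies.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We first describe the hard instances using integer vectors. We then turn any such description into a family of $0/1$ vectors.

\begin{definition}[Gadget]\label{def:gadget}
A \emph{gadget} with parameters $(k,d,H)$ consists of a set $Y\subseteq\Z^d$ of \emph{decoys} with $0\in Y$, a decoding map $\dec:\Q^d\to\{0,1\}^k$, and, for each $\omega\in\{0,1\}^k$, a \emph{needle} $z(\omega)\in\Z^d$ and a weight vector $\theta(\omega)\in\Z^d_{\ge0}$. The entries of all decoys and needles have absolute value at most $H$. We require the following properties.
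\begin{enumerate}[label=(G\arabic*)]
\item For $y,y'\in Y$, the sign of $\ip{\theta(\omega)}{y-y'}$ does not depend on $\omega$.
\item For every $\omega$ and every $y\in Y$, we have $\ip{\theta(\omega)}{z(\omega)}<0\le\ip{\theta(\omega)}y$.
\item If $\gamma\in\Q^d$ satisfies $\ip\gamma{z(\omega)}<\ip\gamma y$ for all $y\in Y$, then $\dec(\gamma)=\omega$.
\end{enumerate}
In a \emph{nonnegative gadget}, (G3) is required only for $\gamma\ge0$.
\end{definition}

In all our gadgets, $Y$ can be listed and $z$, $\theta$, and $\dec$ can be evaluated in time polynomial in $k$, $d$, $H$, and the input length.

\subsection{From gadgets to families}\label{sec:embed}

Fix a gadget, and let
\[
h\coloneqq6H,\qquad b\coloneqq2kh,\qquad n\coloneqq db=12kdH.
\]
We view a vector in $\{0,1\}^n$ as $d$ blocks of length $b$. Its \emph{type} is the vector $y\in\Z^d$ for which block $i$ contains $b/2+y_i$ ones. A vector is \emph{public} if its type belongs to $Y$. Every $y\in Y$ is the type of some vector, since $H\le b/2$.

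Encode $\omega\in\{0,1\}^k$ by a string $C(\omega)\in\{0,1\}^b$, replacing each $0$ by $0^h1^h$ and each $1$ by $1^h0^h$. By decoding each segment to the nearer pattern, we can recover $\omega$ from any string at Hamming distance less than $h$ from $C(\omega)$.

Define $x(\omega)\in\{0,1\}^n$ as follows. Block $i$ is $C(\omega)$ with its first $z_i(\omega)$ zeros flipped if $z_i(\omega)\ge0$, and with its first $|z_i(\omega)|$ ones flipped otherwise. Thus $x(\omega)$ has type $z(\omega)$, and it is not public by (G2). Given $x\in\{0,1\}^n$, decoding its first block identifies the only $\omega$ for which $x=x(\omega)$ is possible.

For $W\subseteq\{0,1\}^k$, let
\[
\cF_W\;\coloneqq\;\{\text{public vectors}\}\cup\{x(\omega):\omega\in W\}.
\]
Let $w(\omega)\in\Z^n$ have every entry in block $i$ equal to $\theta_i(\omega)$. Under $w(\omega)$, a vector of type $y$ has weight $\ip{\theta(\omega)}y$ plus a term independent of $y$. By (G1), comparisons between public vectors have the same answers for all $\omega$. By (G2), if $\omega\in W$, then no minimizer of $w(\omega)$ over $\cF_W$ is public.

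The next lemma shows that optimizing an explicit objective requires very little information about $W$.

\begin{lemma}[Few needles can beat the public vectors]\label{lem:candidates}
Given $c\in\Q^n$, we can compute in polynomial time a public vector of minimum cost, together with a set $L(c)$ of at most $d+1$ strings. The set $L(c)$ contains every $\omega$ for which $x(\omega)$ is strictly cheaper under $c$ than all public vectors. For a nonnegative gadget, the same holds for all $c\ge0$.
\end{lemma}

\begin{proof}
A cheapest vector of a given type is found by sorting each block by cost. Doing this for each $y\in Y$ finds a cheapest public vector.

Let $x^0$ be the cheapest vector of type $0$ found in this way. Let $\gamma_i$ be the $(b/2)$th smallest cost in block $i$. Within this block, the ones of $x^0$ have cost at most $\gamma_i$, and its zeros have cost at least $\gamma_i$. Note that $\gamma\ge0$ if $c\ge0$. Let $L(c)$ consist of $\dec(\gamma)$ and the $d$ strings obtained by decoding the blocks of $x^0$.

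Suppose that $x\coloneqq x(\omega)$ is strictly cheaper than all public vectors, and write $z\coloneqq z(\omega)$. If $x$ and $x^0$ differ in fewer than $5H$ positions of some block, then that block of $x^0$ is at distance less than $6H=h$ from $C(\omega)$. Hence $\omega\in L(c)$.

Otherwise, consider any block $i$. Let $p_i$ count its positions where $x$ is $0$ and $x^0$ is $1$, and let $q_i$ count those where $x$ is $1$ and $x^0$ is $0$. Then $p_i+q_i\ge5H$ and $|q_i-p_i|=|z_i|\le H$, so $p_i,q_i\ge2H$.

Fix $y\in Y$. If $y_i\ge z_i$, flip $y_i-z_i$ positions of the first kind in $x$. If $y_i<z_i$, flip $z_i-y_i$ positions of the second kind. This is possible because $|y_i-z_i|\le2H$, and it increases the cost by at most $\gamma_i(y_i-z_i)$. Doing this in every block gives a public vector $x'$ with
\[
0\;<\;\ip c{x'-x}\;\le\;\ip\gamma{y-z}.
\]
This holds for every $y\in Y$, so (G3) gives $\omega=\dec(\gamma)\in L(c)$.
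\end{proof}

We use the following optimization oracle for $\cF_W$. It tests the strings in $L(c)$ for membership in $W$. It then returns the cheapest among the public vector of Lemma~\ref{lem:candidates} and the vectors $x(\omega)$ with $\omega\in L(c)\cap W$. We let the comparison oracle report an error if an argument is not in $\cF_W$.

\begin{lemma}[Consequences of a gadget]\label{lem:transfer}
Fix a gadget with parameters $(k,d,H)$. If it is a nonnegative gadget, restrict the optimization oracle to nonnegative objectives.
\begin{enumerate}[label=(\roman*)]
\item Suppose that an algorithm with the four oracles of Theorem~\ref{thm:oracle} makes at most $q$ calls and finds a minimizer with probability at least $2/3$ on every instance $(\cF_{\{\omega\}},w(\omega))$. Then $q+1\ge\frac23\cdot2^k/(d+1)$.
\item For a 3-CNF formula $\Phi$ on $k$ variables, let $\cF_\Phi\coloneqq\cF_W$, where $W$ is the set of satisfying assignments. Membership and optimization over $\cF_\Phi$ take polynomial time. If an algorithm given $\Phi$ finds a minimizer from comparisons in time $T$ with probability at least $2/3$ for every $w(\omega)$, then satisfiability of $\Phi$ can be decided with one-sided error in time $(T+1)\poly(n,|\Phi|)$.
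\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider a reference run on $\cF_\emptyset$, in which comparisons are answered using the common order of the public vectors. This run does not depend on $\omega$. Say that it \emph{inspects} $\omega$ if $\omega\in L(c)$ for some optimization call $c$, or if $x(\omega)$ is the output or an argument of a membership or comparison query. Each call, and the output, inspects at most $d+1$ strings.

There are at least $\binom b{b/2}^d\ge2^{n/2}\ge2^k$ public vectors. We can therefore couple a uniform sample from $\cF_{\{\omega\}}$ with one from $\cF_\emptyset$ so that they differ with probability at most $2^{-k}$. If all samples agree and the reference run does not inspect $\omega$, then the run on $(\cF_{\{\omega\}},w(\omega))$ is identical to it. In that case the algorithm does not output the unique minimizer $x(\omega)$. For uniformly random $\omega$, the success probability is thus at most $(q+1)(d+1)2^{-k}$.

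(ii) Membership in $W$ is tested by evaluating $\Phi$, so the first claim follows from Lemma~\ref{lem:candidates}. To decide satisfiability, simulate the algorithm for $T$ steps, answering comparisons between public vectors by their common order. If it ever queries or outputs $x(\omega')$ for a satisfying assignment $\omega'$, report that $\Phi$ is satisfiable. Otherwise, report that it is not.

Suppose that $\omega$ satisfies $\Phi$. Until it finds a satisfying assignment, the simulation agrees with the run on weights $w(\omega)$. With probability at least $2/3$, that run outputs a minimizer, which is not public. The simulation therefore finds a satisfying assignment with probability at least $2/3$.
\end{proof}

\subsection{A gadget from binary search}\label{sec:tree}

Fix integers $K,\ell\ge1$, and let
\[
k\coloneqq K\ell,\qquad m\coloneqq2^\ell,\qquad Q\coloneqq48k,\qquad R\coloneqq Q+2.
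\]
We read $\omega\in\{0,1\}^k$ as a tuple of thresholds $\tau_1,\ldots,\tau_K\in\{0,\ldots,m-1\}$. Introduce a set $U$ of \emph{variables}, consisting of $t$ and of $a_{j,\nu}$ for $j\in[K]$ and $\nu\in[m-1]$. Their \emph{intended values} under $\omega$ are
\[
t=1,\qquad a_{j,\nu}=\mathbf 1[\tau_j<\nu].
\]

For each $u\in U$ and each \emph{level} $r\in\{0,\ldots,2K-1\}$, we define a vector $e_u^r\in\Z^d$ such that $\ip{\theta(\omega)}{e_u^r}$ is $R^r$ times the intended value of $u$. There are two versions.
\begin{itemize}
\item In the \emph{flat} version, $d=|U|$ and $e_u^r$ is $R^r$ times the unit vector of $u$. The entries of $\theta(\omega)$ are the intended values.
\item In the \emph{chained} version, $d=2K|U|$ and the $e_u^r$ are distinct unit vectors. The entry of $\theta(\omega)$ for $(u,r)$ is $R^r$ times the intended value of $u$.
\end{itemize}

The \emph{literals} are the expressions $a_{j,\nu}$ and $t-a_{j,\nu}$. We define $e_\mu^r$ and the intended value of a literal $\mu$ by linearity. Each literal receives a level and a rank:
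\[
\begin{array}{lll}
a_{j,\nu}: & \text{level }2j-2, & \text{rank }m+\nu,\\[2pt]
t-a_{j,\nu}: & \text{level }2j-1, & \text{rank }2m-\nu.
\end{array}
\]
The decoys are the zero vector and the following vectors:
\begin{align}
&\pm\bigl(Re_u^r-e_u^{r+1}\bigr)&&\text{for }u\in U\text{ and }0\le r<2K-1,\label{eq:links}\\
&Qm\,e_\mu^r+\rho\,e_t^r&&\text{for each literal }\mu\text{, with level }r\text{ and rank }\rho.\label{eq:guards}
\end{align}
In the flat version, the vectors in~\eqref{eq:links} are zero.

Binary search determines $\tau_j$ using $\ell$ questions of the form ``is $\tau_j<\nu$?'' For each such question, select the literal $t-a_{j,\nu}$ if the answer is yes, and $a_{j,\nu}$ if it is no. Let $\Lambda(\omega)$ be the set of the $k$ literals selected over all $j$. Each has intended value $0$. Define
\[
z(\omega)\;\coloneqq\;4\sum_{\mu\in\Lambda(\omega)}e_\mu^0\;-\;e_t^0.
\]
Finally, $\dec(\gamma)$ runs the $K$ binary searches, answering yes exactly when $\ip\gamma{e^0_{a_{j,\nu}}}>\frac12\ip\gamma{e_t^0}$.

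\begin{lemma}[The binary-search gadget]\label{lem:tree}
Both versions are gadgets. We can take $H=R^{2K}m$ in the flat version and $H=Rm$ in the chained version.
\end{lemma}

\begin{proof}
The bounds on the entries follow from $Qm+\rho<Rm$ and $4k\le R$.

Under $\theta(\omega)$, the vectors in~\eqref{eq:links} have weight $0$. The vector in~\eqref{eq:guards} has weight $R^r(Qm\bar\mu+\rho)$, where $\bar\mu\in\{0,1\}$ is the intended value of $\mu$. Since $m<\rho<2m$, this weight lies strictly between $mR^r$ and $mR^{r+1}$. Decoys at different levels are therefore ordered by level. Within a level, $\bar\mu$ is a nondecreasing function of the rank, so the decoys are strictly ordered by rank. This proves (G1). All decoys have nonnegative weight and $z(\omega)$ has weight $-1$, which proves (G2).

For (G3), suppose that $\ip\gamma{z(\omega)}<\ip\gamma y$ for every decoy $y$. For a variable or literal $u$, write $u^{(r)}\coloneqq\ip\gamma{e_u^r}$, and abbreviate $u^{(0)}$ to $u$. Let
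\[
\Delta\;\coloneqq\;-\ip\gamma{z(\omega)}\;=\;t-4\sum_{\mu\in\Lambda(\omega)}\mu.
\]
Then $\ip\gamma y>-\Delta$ for every decoy $y$. In particular, $\Delta>0$.

The decoys in~\eqref{eq:links} give $|Ru^{(r)}-u^{(r+1)}|<\Delta$ for each variable $u$. Dividing by $R^{r+1}$ and summing over levels gives
\[
\bigl|R^{-r}u^{(r)}-u\bigr|\;\le\;\frac{\Delta}{R-1}\;=\;\frac\Delta{Q+1}.
\]
Now divide the inequality for a decoy in~\eqref{eq:guards} by $R^r$. A literal involves at most two variables, so
\[
Qm\,\mu+\rho\,t\;>\;-\Delta-(2Qm+\rho)\frac\Delta{Q+1}\;\ge\;-3m\Delta.
\]
Hence every literal satisfies
\begin{equation}\label{eq:literal}
\mu\;>\;-\frac{2|t|+3\Delta}{Q}.
\end{equation}
Substituting~\eqref{eq:literal} into the definition of $\Delta$ and using $Q=48k$ gives $\Delta<t+|t|/6+\Delta/4$. Since $\Delta>0$, this implies $t>0$ and $\Delta<2t$. By~\eqref{eq:literal}, every literal is therefore greater than $-t/(6k)$.

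It follows that each $\mu\in\Lambda(\omega)$ satisfies
\[
4\mu\;=\;t-\Delta-4\sum_{\mu'\in\Lambda(\omega)\setminus\{\mu\}}\mu'\;<\;t+\frac{4k\,t}{6k}\;<\;2t.
\]
Thus $\mu<t/2$. For each question asked in the search for $\tau_j$, this means that $a_{j,\nu}>t/2$ if the correct answer is yes, and $a_{j,\nu}<t/2$ if it is no. The decoder follows all $K$ searches correctly, so $\dec(\gamma)=\omega$.
\end{proof}

\subsection{A gadget for nonnegative objectives}\label{sec:nonneg}

When objectives must be nonnegative, the decoys in~\eqref{eq:guards} are no longer needed to bound the literals from below. This removes the need for many levels.

\begin{lemma}[The nonnegative gadget]\label{lem:nonneg}
For every $k\ge2$, there is a nonnegative gadget with parameters $(k,\,2k+1,\,2k)$ such that every $\theta(\omega)$ has entries in $\{0,1\}$ and $Y$ spans $\R^{2k+1}$.
\end{lemma}

\begin{proof}
Name the coordinates $t$ and $(i,\beta)$, for $i\in[k]$ and $\beta\in\{0,1\}$. Let $\theta(\omega)$ be $0$ in the coordinates $(i,\omega_i)$ and $1$ in all others. Let
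\[
z(\omega)\;\coloneqq\;4\sum_{i=1}^k e_{i,\omega_i}-e_t.
\]
The decoys are $0$, $e_t$, and, for each $i\in[k]$, the vectors
\[
\pm2(e_{i,0}+e_{i,1}-e_t)\qquad\text{and}\qquad 2i\,e_t+e_{i,0}.
\]
They span $\R^{2k+1}$. Their weights under $\theta(\omega)$ are, respectively, $0$, $1$, $0$, and a number in $\{2i,2i+1\}$. The needle has weight $-1$. Thus (G1) and (G2) hold.

Let $\dec(\gamma)$ choose, for each $i$, a bit $\beta$ minimizing $\gamma_{i,\beta}$. Suppose that $\gamma\ge0$ prefers $z(\omega)$ to every decoy. Then $-\gamma_t\le\ip\gamma{z(\omega)}<0$, so $\gamma_{i,\omega_i}<\gamma_t/4$ for every $i$. The decoys also give $2(\gamma_{i,0}+\gamma_{i,1}-\gamma_t)>-\gamma_t$. Hence $\gamma_{i,1-\omega_i}>\gamma_t/4$, and $\dec(\gamma)=\omega$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:oracle} and~\ref{thm:explicit}}

Recall that a gadget gives a family on $n=12kdH$ coordinates. We use one gadget for each setting.
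\begin{enumerate}[label=(\roman*)]
\item Take the flat binary-search gadget with $\ell\ge4$ and $K=\lfloor\ell/\log_2\ell\rfloor$. The weights lie in $\{0,1\}$. Since $R=O(\ell^2)$, we have $R^{2K}=2^{O(\ell)}$ and $n=2^{\Theta(\ell)}$. Thus $k=K\ell=\Theta(\log^2n/\log\log n)$.
\item Take the chained binary-search gadget with $\ell=1$ and $K=k$. Then $d=2k(k+1)$ and $H=\Theta(k)$, so $n=\Theta(k^4)$. The weights are at most $R^{2k}=2^{O(k\log k)}$.
\item Take the nonnegative gadget. The weights lie in $\{0,1\}$, and $n=\Theta(k^3)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
In each setting, $d=2^{o(k)}$. Lemma~\ref{lem:transfer}(i) therefore gives $q=2^{\Omega(k)}$, and substituting the values of $k$ gives the three bounds.

It remains to consider value queries. In settings (i) and (ii), we query an affine basis from Lemma~\ref{lem:spanner}. This determines the objective on $\cF$, and one optimization call finds a minimizer. In setting (iii), the differences of vectors of type $0$ span all vectors whose block sums are zero, and $Y$ spans $\R^d$. The public vectors thus contain an efficiently computable affine basis of $\R^n$. Querying it determines $w$, which is a valid input to the nonnegative oracle.
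\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Use the families $\cF_\Phi$ of Lemma~\ref{lem:transfer}(ii), after removing repeated clauses so that $|\Phi|=\poly(k)$. In settings (ii) and (iii), we have $n=\poly(k)$. A polynomial-time comparison algorithm would then place 3-SAT in $\mathrm{RP}$.

In setting (i), consecutive available values of $k$ differ by a bounded factor, so we can pad any formula with unused variables at a constant-factor cost. A running time of $n^{o(\log n/\log\log n)}$ equals $2^{o(k)}$, and $\poly(n)=2^{o(k)}$. Such an algorithm would therefore decide 3-SAT in randomized time $2^{o(k)}$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Our theorems settle whether a general polynomial-time reduction exists. They do not settle the following questions.
\begin{enumerate}[itemsep=4pt]
\item \textbf{The exact exponent.} For polynomially bounded integer weights, the worst-case cost lies between $2^{\Omega(\log^2n/\log\log n)}$ and $2^{O(\log^3n)}$. We do not know which end is closer to the truth. We also do not know whether polynomial time suffices for each fixed $\eps$ in Theorem~\ref{thm:upper}.

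\item \textbf{Classical polytopes.} The hard families in Section~\ref{sec:lower} are constructed for the purpose, and they do not rule out polynomial time for any particular classical problem. Can Corollary~\ref{cor:exact}(ii) be improved to polynomial time for all totally unimodular programs?

\item \textbf{Cuts and submodular functions.} Theorem~\ref{thm:upper} calls the optimization oracle on vectors that may have negative entries, so it does not apply to minimum cut. It also leaves unchanged the $O(n^3)$ comparison bound of~\cite{FW} for symmetric submodular minimization. By Theorem~\ref{thm:oracle}(iii), an extension to cut problems must use more than tractability for nonnegative weights. Which additional property is enough?
\end{enumerate}

\end{document}
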